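\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{Area}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Si{\Sigma}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hfill\ensuremath{\Box}\par\medskip}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\qed}

\begin{document}

\title{The structure of embedded disks with bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
The work of Colding and Minicozzi describes embedded minimal disks in $\R^3$ without any bound on their area or total curvature. In this paper we prove that their one-sided curvature estimate and their structure theorem hold for properly embedded disks whose mean curvature is merely small in $L^\infty$ or in $L^p$, $p>2$. As a consequence we obtain an interior curvature estimate for embedded disks in a three-manifold whose mean curvature varies between two positive constants.
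\end{abstract}

\section{Introduction.}

Many estimates for the second fundamental form $A$ of a surface in $\R^3$ start from a bound on its area or on its total curvature $\int|A|^2$, see for instance~\cite{cs,ss}. Colding and Minicozzi~\cite{cm2,cm4} showed that embedded minimal disks can be understood with no such bound. Their one-sided curvature estimate says that a disk which comes close to a plane without crossing it is a graph there. Their structure theorem says that a disk with large curvature is a double spiral staircase.

Meeks and Tinaglia~\cite{mt1,mt2,mt3} extended this theory to disks of constant mean curvature in $\R^3$. Much less is known when the mean curvature $H$ is not constant. Bourni and Tinaglia~\cite{bt1,bt2} proved interior estimates when $H$ is small in $W^{1,p}$ or in $L^p$, assuming a bound on the total curvature. Tinaglia~\cite{tin} found, under integral bounds on $H$ and $\nabla H$, a multi-valued graph on the scale of the curvature near a point where $|A|$ is large.

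In this paper we prove both theorems of Colding and Minicozzi assuming only an inequality for $H$. Fix $p\in(2,\infty)$. We say that a surface $\Si$, properly embedded in a ball of radius $s$, is {\it $\e$-minimal} if there is a function $h\ge0$ such that
\begin{equation}\label{emin}
|H|\le\e\left(|A|+s^{-1}\right)+h,\qquad s^{p-2}\int_\Si h^p\le\e^p.
\end{equation}
The main cases are $s\sup|H|\le\e$ and $s^{p-2}\int_\Si|H|^p\le\e^p$. The term $\e|A|$ makes the results apply to surfaces with bounded mean curvature in small balls of any Riemannian three-manifold.

\begin{theorem}\label{onesided}
Given $p>2$, there exists $\e=\e(p)>0$ such that the following holds. Let $\Si$ be an $\e$-minimal disk, properly embedded in $B_s$ and contained in $\{x_3>0\}$. Then each component $\Si'$ of $\Si\cap B_{s/2}$ that meets $B_{\e s}$ is a graph over a domain in $\{x_3=0\}$ with gradient at most $1$, and
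\[s^{p-2}\int_{\Si'}|A|^p\le1.\]
If in addition $s^{2p-2}\int_\Si|\nabla H|^p\le\e^p$, then $\sup_{\Si'}|A|^2\le s^{-2}$.
\end{theorem}

\begin{theorem}\label{structure}
Let $\Si_j$ be $\e_j$-minimal disks properly embedded in $B_{R_j}$, where $\e_j\to0$ and $R_j\to\infty$. Then a subsequence converges either
\begin{itemize}
\item[i.] in $\R^3$, to a closed, possibly empty, family of parallel planes, or
\item[ii.] in $\R^3$, to a helicoid, or
\item[iii.] in the complement of one straight line, to the foliation by the planes orthogonal to that line. In this case, near each point of the line, suitable dilations of the $\Si_j$ subconverge to a helicoid with axis parallel to it.
\end{itemize}
\end{theorem}

When $H$ stays away from zero we show that small helicoids cannot form at all. This gives a counterpart, for variable mean curvature and in any ambient metric, of the curvature estimate of Meeks and Tinaglia~\cite{mt1}.

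\begin{theorem}\label{positive}
Let $N$ be $\R^3$ or a closed Riemannian three-manifold. Given $0<H_0\le H_1$, there exists $s_0>0$ and, for each $s\in(0,s_0]$, there exist $r,C>0$ such that the following holds. Let $\Si$ be a surface containing $x$ and properly embedded in the geodesic ball $B^N_s(x)$, with
\[H_0\le|H|\le H_1,\]
and suppose that either
\begin{itemize}
\item[i.] $\Si$ is a disk, or
\item[ii.] $\Si=M\cap B_s^N(x)$, for a surface $M$ whose injectivity radius is at least $s$ at the points of $\Si$.
\end{itemize}
Then, in normal coordinates at $x$, the tangent planes of $\Si\cap B_r$ have slope at most $1$ over $T_x\Si$, and
\[|A|(x)\le C\big(1+\sup_\Si|\nabla H|\big).\]
\end{theorem}

Here surfaces are smooth, have no boundary and need not be connected, and $H$ is the trace of $A$. An embedded surface is properly embedded in an open set if it is a closed subset of it. $B_s(x)$ is an open Euclidean ball, $B_s=B_s(0)$ and $D_s=B_s\cap\{x_3=0\}$. The slope of one plane over another is the tangent of the angle between them. The convergence in Theorem~\ref{structure} is $C^1$ convergence of local graphs, with any multiplicity, see the beginning of Section~\ref{limits}. Theorems~\ref{onesided} and~\ref{structure} also hold with a bound on the injectivity radius in place of the assumption that the surfaces are disks, see Lemma~\ref{neck}.

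The proofs in~\cite{cm2,cm4,mt1} use the surface as a barrier for stable minimal surfaces, and use the equation satisfied by the difference of two sheets. The inequality~\eqref{emin} gives neither. We argue instead by induction on the scale, in the manner of Perelman's canonical neighborhood theorem~\cite[\S12]{per}. We use the theory of minimal surfaces, through the results of Meeks, P\'erez, Ros and Rosenberg stated in Section~\ref{limits}, so we do not obtain a new proof in the minimal case.

The paper is organized as follows. In Section~\ref{graphs} we show that the tangent plane of an embedded, almost minimal multi-valued graph cannot drift from one scale to another, Lemma~\ref{drift}. In Section~\ref{limits} we find helicoids where the curvature concentrates. In Section~\ref{CM} we prove that their sheets extend to a definite scale, Theorem~\ref{extend}, and deduce Theorems~\ref{onesided} and~\ref{structure}. We also show that $p>2$, the smallness of $\e$ and properness are all needed, Remark~\ref{sharp}. Finally, in Section~\ref{pos} we prove Theorem~\ref{positive} and derive bounds for area and total curvature, Corollary~\ref{area}.

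\section{Multi-valued graphs}\label{graphs}

Throughout the paper $\beta=\min\{\frac14,1-\frac2p\}$, and $c$ denotes a constant that may change from line to line and depends only on $p$, unless otherwise stated.

Suppose that an $\e$-minimal surface in $B_1$ contains the graph of a function $u$ with $|\nabla u|\le\eta\le1$. Since $|A|\le|D^2u|$, the formula for the mean curvature of a graph gives
\begin{equation}\label{grapheq}
|\Delta u|\le(\eta^2+2\e)|D^2u|+2(\e+h).
\end{equation}
We therefore study the inequality
\begin{equation}\label{ineq}
|\Delta u|\le\kappa|D^2u|+f,\qquad 0\le f\in L^p.
\end{equation}
For $\kappa\le\kappa_0(p)$ its solutions satisfy an interior $W^{2,p}$ estimate and a Harnack inequality, see Lemma~\ref{elliptic} in the Appendix.

We use polar coordinates $(r,\theta)\in(0,\infty)\times\R$ on the universal cover of the punctured plane. Derivatives are taken with respect to $x_1,x_2$. The next three lemmas are related to the sublinear growth of the separation of a minimal multi-valued graph, which is a basic tool in~\cite{cm2,cm4}.

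\begin{lemma}\label{barrier}
Let $w\ge0$ be continuous and superharmonic on $\{r>0,\ |\theta|<2\pi\}$. If $w(r,0)=o(r^{1/2})$ as $r\to0$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Otherwise $w>0$. Let $m=\min_{|\theta|\le\pi}w(1,\theta)>0$. The maximum principle on $\{0<r<1,\ |\theta|<\pi\}$ gives $w\ge m\,r^{1/2}\cos(\theta/2)$, a contradiction.
\end{proof}

\begin{lemma}\label{drift}
There exists $\kappa=\kappa(p)\in(0,\kappa_0]$ such that the following holds. Let $u$ be a $C^2$ function on $\{r_0\le r\le\frac12,\ |\theta|\le4\pi\}$ that satisfies \eqref{ineq} with $\|f\|_{L^p}\le1$. If $|\nabla u|\le1$, and $u(r,\theta+2\pi)>u(r,\theta)$ wherever both sides are defined, then for $2r_0\le r\le t\le\frac14$
\[|\nabla u(t,0)-\nabla u(r,0)|\le c\left((r_0/r)^\beta+t^\beta\right).\]
\end{lemma}

\begin{proof}
For $t\in[2r_0,\frac14]$ let $\Omega_t=\{t/2\le r\le2t,\ |\theta|\le2\pi\}$ and
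\[Q_u(t)=t^{-1}\min_\varphi\max_{\Omega_t}|u-\varphi|,\qquad\omega(t)=(r_0/t)^\beta+t^\beta,\]
where $\varphi$ ranges over the affine functions of $x_1,x_2$. Let $\varphi_t$ be a minimizer. The gradient bound gives $Q_u\le c$. Comparing on $\Omega_t\cap\Omega_{t'}$, we have for $t\le t'\le2t$
\begin{equation}\label{affine}
|\nabla\varphi_t-\nabla\varphi_{t'}|+t^{-1}|\varphi_t(0)-\varphi_{t'}(0)|\le c\,(Q_u(t)+Q_u(t')).
\end{equation}

We claim that $Q_u\le c\,\omega$ if $\kappa$ is small. If not, there are $u_j,f_j,r_{0,j}$ as in the statement, with $\kappa_j\to0$, for which the maximum $M_j$ of $Q_{u_j}/\omega_j$ tends to infinity. Suppose it is attained at $t_j$. Then $\omega_j(t_j)\to0$, so $t_j\to0$ and $r_{0,j}/t_j\to0$. Set
\[v_j(x)=\frac{(u_j-\varphi_{t_j})(t_jx)}{t_j\,Q_{u_j}(t_j)}.\]
This function satisfies \eqref{ineq} with $\kappa_j$ and a function $\tilde f_j$ such that
$\|\tilde f_j\|_{L^p}\le t_j^{1-2/p}/Q_{u_j}(t_j)\le1/M_j$. By the choice of $t_j$,
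\begin{equation}\label{growth}
\max_{\Omega_1}|v_j|=Q_{v_j}(1)=1,\qquad Q_{v_j}(t)\le\max\{t,1/t\}^\beta,
\end{equation}
for $t$ in intervals that exhaust $(0,\infty)$. Summing \eqref{affine} over dyadic scales gives $|v_j|\le c(1+r^{1+\beta})$ for $|\theta|\le2\pi$. By Lemma~\ref{elliptic}, $v_j$ is bounded in $W^{2,p}_{loc}(\{|\theta|<2\pi\})$.

We use embeddedness to enlarge this sector. On $\{|\theta|<2\pi\}$ the function $w_j(r,\theta)=v_j(r,\theta+2\pi)-v_j(r,\theta)$ is positive, $w_j(1,0)\le2$, and
\[|\Delta w_j|\le\kappa_j|D^2w_j|+\left(2\kappa_j|D^2v_j|+\tilde f_j+\tilde f_j(r,\theta+2\pi)\right).\]
The term in parentheses is bounded in $L^p_{loc}$, so $w_j$ is locally uniformly bounded by the Harnack inequality. The same applies to $v_j(r,\theta)-v_j(r,\theta-2\pi)$. Hence $v_j$ is locally uniformly bounded on $\{|\theta|<4\pi\}$. By Lemma~\ref{elliptic} a subsequence converges there, in $C^1_{loc}$, to a harmonic function $v$, which satisfies \eqref{growth}.

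The harmonic function $w=v(r,\theta+2\pi)-v(r,\theta)$ is non-negative, and $w(r,0)\le2rQ_v(r)\le2r^{3/4}$ for $r\le1$. By Lemma~\ref{barrier} it vanishes. Thus $v$ is a harmonic function on the punctured plane with $|v|\le c(1+r^{1+\beta})$, and so it is affine. This contradicts $Q_v(1)=1$ and proves the claim.

Applying Lemma~\ref{elliptic} to $u-\varphi_t$ on the disk of radius $t/2$ centered at $(t,0)$, we get
\[|\nabla u(t,0)-\nabla\varphi_t|\le c\,(Q_u(t)+t^{1-2/p})\le c\,\omega(t).\]
The lemma follows by summing \eqref{affine} over the dyadic scales between $r$ and $t$.
\end{proof}

\begin{lemma}\label{separation}
Let $w\ge0$ be a $C^1$ weak solution on $\{0<r<\frac12,\ |\theta|<2\pi\}$ of a uniformly elliptic equation with bounded coefficients
\begin{equation}\label{linear}
\dvg(M\nabla w+wb_1)+b_2\cdot\nabla w+b_3w=-f,
\end{equation}
where $M\to I$ uniformly as $r\to0$, and $\lambda\le f\le C\lambda$ for some constants $\lambda\ge0$ and $C$. If $w(r,0)=O(r)$, then $\lambda=0$ and $w\equiv0$.
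\end{lemma}

\begin{proof}
Otherwise $m(t)=w(t,0)+\lambda t^2$ is positive for every $t$; when $\lambda=0$ this follows from the Harnack inequality. Since $t^{-3/4}m(t)\to0$, there are $t_j\to0$ such that $m(t)\le(t/t_j)^{3/4}m(t_j)$ for all $t\le t_j$. Let $w_j(x)=w(t_jx)/m(t_j)$ and $\mu_j=\lambda t_j^2/m(t_j)$, so that $w_j(1,0)+\mu_j=1$.

The $w_j$ solve equations of the form \eqref{linear}, with $\mu_j\le f_j\le C\mu_j$, whose coefficients converge locally uniformly to those of the Laplacian. By the Harnack and H\"older estimates~\cite[Theorems 8.17, 8.18, 8.24]{gt} and the Caccioppoli inequality, a subsequence converges locally uniformly and weakly in $W^{1,2}_{loc}$. With $\mu=\lim\mu_j$, the limit $w_\infty\ge0$ satisfies
\[\Delta w_\infty\le-\mu,\qquad w_\infty(1,0)+\mu=1,\qquad w_\infty(r,0)\le r^{3/4}\ \text{ for } r\le1.\]
Lemma~\ref{barrier} gives $w_\infty\equiv0$, which is incompatible with the first two relations.
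\end{proof}

From now on $\eta_0=\kappa/10\le1/20$, with $\kappa$ as in Lemma~\ref{drift}.

\section{Limits of almost minimal surfaces}\label{limits}

We need only one topological property of disks. We say that a surface $\Si$, properly embedded in a ball $B$, {\it has no necks} if, whenever $B_{10\ell}(x)\subset B$, every closed curve in $\Si$ through $x$ of length at most $\ell$ is null-homotopic in $\Si\cap B_{10\ell}(x)$. By Lemma~\ref{neck}, $\e$-minimal disks with $\e<1/4$ have no necks. Both this property and \eqref{emin} are preserved by similarities and by restriction to a smaller ball. We make such restrictions without comment. A sequence $\Si_j$ is {\it admissible} if $\Si_j$ is $\e_j$-minimal and has no necks in $B_{R_j}$, where $\e_j\to0$ and $R_j\to\infty$.

For $x\in B$ let $\rho_\Si(x)$ be the supremum of the radii $r$ such that $B_r(x)\subset B$ and all the tangent planes of $\Si\cap B_r(x)$ have slope at most $\eta_0$ over one plane $P$ through $x$. This function is positive and $1$-Lipschitz. For such $r$, lifting paths from $P$ shows that each point of $\Si\cap B_{r/2}(x)$ lies on a graph in $\Si$ over $P\cap B_{r/2}(x)$, with gradient at most $\eta_0$. We call these {\it local graphs}. Two of them are equal or disjoint.

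Consider $\e_j$-minimal surfaces $\Si_j$, with $\e_j\to0$, in a fixed ball or in balls exhausting $\R^3$, and write $\rho_j=\rho_{\Si_j}$. After passing to a subsequence, $\min\{\rho_j,1\}$ converges locally uniformly and the $\Si_j$ converge as closed sets. The {\it singular set} is the closed set $S=\{x:\rho_j(x)\to0\}$. Away from $S$ the local graphs have a uniform size. By \eqref{grapheq} and Lemma~\ref{elliptic} they subconverge, in $C^1$ and weakly in $W^{2,p}$, to minimal graphs. These are ordered, hence equal or disjoint by the maximum principle. So the limit set is a minimal lamination $\cL$ of the complement of $S$, and tangent planes converge there. We write $\Si_j\to(\cL,S)$.

A leaf is a {\it limit leaf} if its local graphs are accumulated by other local graphs of $\cL$. The limit leaves form a sublamination. We use the following results.

\begin{itemize}
\item[(A)] The two-sided cover of a limit leaf of a minimal lamination is stable~\cite[Theorem 1 and Remark 1]{mpr1}. A two-sided stable minimal surface in $\R^3$ satisfies $|A|\le c/r$ at the center of a relatively compact geodesic ball of radius $r$~\cite{sch}. In particular it is a plane if it is complete and connected.
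\item[(B)] A minimal lamination of $B_t(q)\setminus\{q\}$ for which $|A|(x)\,|x-q|$ is bounded near $q$ extends to a minimal lamination of $B_t(q)$~\cite[Theorem 1.1]{mpr2}.
\item[(C)] Let $Z\subset\R^3$ be closed and countable, possibly empty. If a minimal lamination of $\R^3\setminus Z$ has a non-flat leaf of finite genus, then this is its only leaf, and its closure is a smooth surface properly embedded in $\R^3$~\cite[Theorem 4.1, item 6]{mpr3}.
\item[(D)] A non-flat, simply connected minimal surface properly embedded in $\R^3$ is a helicoid~\cite{mr}.
\end{itemize}

\begin{lemma}\label{lift}
Let $\Si_j\to(\cL,S)$ and let $K$ be a compact, connected, two-sided domain in a leaf that is not a limit leaf. For large $j$, the part of $\Si_j$ in a small fixed normal neighborhood of $K$ is a non-empty finite union of disjoint normal graphs over $K$, which converge to $K$ in $C^1$.
\end{lemma}

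\begin{proof}
Choose a neighborhood $K\times[-t,t]$ that meets $\cL$ only in $K$. For large $j$ its intersection with $\Si_j$ is compact, non-empty, close to $K$ and almost orthogonal to the fibers. It is therefore a finite cover of $K$. The cover is trivial, since the points of each fiber are ordered.
\end{proof}

The use of (C) in the next lemma follows Meeks and Tinaglia~\cite{mt3}.

\begin{lemma}\label{leaves}
Let $\Si_j\to(\cL,S)$ be admissible. Suppose that there is a family of parallel planes $P$, which cover $S$ and each meet $S$ in a discrete set, such that the limit leaves are exactly the sets $P\setminus S$. Then either all leaves are parallel planes with the points of $S$ removed, or $S=\emptyset$ and $\cL$ is a helicoid.
\end{lemma}

Note that by (A) the hypothesis holds whenever $S=\emptyset$.

\begin{proof}
The union $X$ of the given planes is closed. Let $L$ be a leaf not contained in $X$ and let $V$ be the component of $\R^3\setminus X$ that contains it. Then $V$ is a slab, a half-space or $\R^3$. It contains no limit leaves and no points of $S$, so $L$ is properly embedded in $V$ and hence two-sided. If $L$ is flat it is a whole plane, since it cannot meet the leaves in $\partial V$ transversally. So the first alternative holds if all leaves are flat.

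Suppose $L$ is not flat. If it had positive genus, it would contain two closed curves crossing exactly once. By Lemma~\ref{lift} so would $\Si_j$, with uniformly bounded lengths and in a fixed ball. Such curves are not null-homotopic, contrary to the absence of necks. Thus $L$ has genus zero. The leaves in $\overline V$ form a lamination of $\R^3\setminus(S\cap\partial V)$, and by (C) its only leaf is $L$. Hence $\partial V=\emptyset$, so that $S=\emptyset$ and $\cL=L$.

A closed curve in $L$ lifts, by Lemma~\ref{lift}, to closed curves in $\Si_j$ that are null-homotopic in $\Si_j\cap B_R$ for a fixed $R$. For large $j$ this set lies in a tubular neighborhood of $L$, and we can project the homotopy to $L$. So $L$ is simply connected and (D) applies.
\end{proof}

Let $\cH=\{(t\cos\theta,t\sin\theta,\theta):t,\theta\in\R\}$. A {\it helicoidal blow-up} of $\Si_j$ at $q$, with direction $\nu$, consists of points $q_j\to q$ and scales $a_j\to0$ such that, along a subsequence,
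\[a_j^{-1}(\Si_j-q_j)\to(O\cH,\emptyset)\]
for an orthogonal map $O$ with $Oe_3=\nu$.

\begin{lemma}\label{blowup}
Let $\Si_j$ be $\e_j$-minimal and have no necks in $B_{s_j}(q)$, where $s_j\le1$ and $\e_j\to0$. If $\rho_j(q)/s_j\to0$, then there is a helicoidal blow-up at $q$.
\end{lemma}

\begin{proof}
Let $t_j=(s_j\rho_j(q))^{1/2}\to0$. Let $K_j$ be the maximum of $(t_j-|y-q|)/\rho_j(y)$ on $\overline{B}_{t_j}(q)$, attained at $y_j$, and let $\lambda_j=\rho_j(y_j)$. Then $K_j\to\infty$, $\lambda_j\le\rho_j(q)$, and $\rho_j\ge\lambda_j/2$ on $B_{K_j\lambda_j/2}(y_j)$. The sequence $\lambda_j^{-1}(\Si_j-y_j)$ is admissible, has empty singular set and has $\rho(0)=1$. A subsequence cannot converge to parallel planes or to the empty set, since then $\rho(0)\to\infty$. By Lemma~\ref{leaves} it subconverges to a helicoid. It remains to adjust the centers and the scales.
\end{proof}

For $\eta\in(0,\eta_0]$, a point $q$, a scale $a>0$ and a unit vector $\nu$, define
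\[W(q,a,\nu)=\Big\{x:\ \dist(x,q+\R\nu)\ge\max\{4a/\eta,\ \eta\,|(x-q)\cdot\nu|\}\Big\}.\]
At distance $r$ from its axis, $\cH$ has slope $1/r$ over $\{x_3=0\}$. So its slope in $W(0,1,e_3)$ is at most $\eta/4$. We now describe what happens if a similar bound persists up to a fixed scale.

\begin{lemma}\label{sheets}
Let $\Si_j$ be $\eta_0$-minimal in $B_1$, and suppose that $a_j\to0$ and $a_j^{-1}\Si_j\to(\cH,\emptyset)$. Suppose that $\Si_j$ has slope at most $\eta$ over $\{x_3=0\}$ in $W(0,a_j,e_3)$, and let $r_j=5a_j/\eta$. Then for large $j$ the surface $\Si_j$ contains the graphs of three functions $u_j^0<u_j^1<u_j^2$ on $\{r_j\le r\le\frac12,\ |\theta|\le8\pi\}$ such that
\begin{itemize}
\item[i.] $u_j^k(r,\theta+2\pi)>u_j^k(r,\theta)$;
\item[ii.] any continuous unit normal of $\Si_j$ points up on the graph of $u_j^k$ if and only if it points down on the graph of $u_j^{k+1}$;
\item[iii.] a subsequence of $u_j^k$ converges in $C^1_{loc}(\{0<r<\frac12,\ |\theta|\le4\pi\})$ to a function $u^k$ with $|u^k|\le r$ and $|\nabla u^k|\le\min\{\eta,\,cr^\beta\}$.
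\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lift}, $a_j^{-1}\Si_j$ contains a small normal graph over the part $\{|t|\le6/\eta,\ |\theta|\le11\pi\}$ of $\cH$. Using this one graph, define $u_j^k(r_j,\theta)=a_j(\theta+k\pi+o(1))$ for $k=0,1,2$. Extend $u_j^k$ by lifting radial segments to $\Si_j$. Along such a lift
\[|u_j^k|\le35a_j+\eta(r-r_j)\le7\eta r.\]
So for $r\le\frac12$ the lift stays in a compact subset of the interior of $W(0,a_j,e_3)\cap B_1$, and it can be continued because $\Si_j$ is proper. Distinct lifts of a segment never meet, which gives (i) and the ordering. The vertical component of the normal of $\cH$ changes sign with $t$, which gives (ii).

By \eqref{grapheq} and Lemma~\ref{elliptic} a subsequence converges in $C^1_{loc}$. By \eqref{grapheq} and the choice of $\eta_0$, Lemma~\ref{drift} applies to $u_j^k$ on the sector centered at any angle $\theta$ with $|\theta|\le4\pi$. Hence for $\Lambda\ge2$, $t\le\frac14$ and large $j$
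\[|\nabla u_j^k(t,\theta)|\le|\nabla u_j^k(\Lambda r_j,\theta)|+c(\Lambda^{-\beta}+t^\beta).\]
The first term on the right tends to $\eta/(5\Lambda)$, since $a_j^{-1}\Si_j\to\cH$. Letting $j\to\infty$ and then $\Lambda\to\infty$ proves (iii).
\end{proof}

\section{Colding-Minicozzi structure theorem generalized}\label{CM}

The goal of this section is to show that the slope hypothesis of Lemma~\ref{sheets} holds automatically. Fix $\eta\in(0,\eta_0]$.

Call two surfaces {\it $\delta$-close} if each point of either one in $B_{1/\delta}$ is within distance $\delta$ of a point of the other, with the two tangent planes making an angle at most $\delta$. We fix $\delta=\delta(p,\eta)\le1/10$ so small that:
\begin{itemize}
\item[(a)] a surface properly embedded in $B_{2/\delta}$ and $\delta$-close to $\cH$ has $\rho\ge\delta$ on $B_3$, and has two points in $B_2$ whose tangent planes make an angle at least $1$;
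\item[(b)] a helicoid that is $2\delta$-close to $\cH$ has its axis at an angle at most $\eta/4$ from the vertical, and has slope at most $\eta/2$ over $\{x_3=0\}$ in $W(0,1,e_3)$.
\end{itemize}
For (a), use the uniform continuity of the tangent plane of $\cH\cap B_4$, and the points $0$ and $\frac\pi2e_3$. For (b), note that as $\delta\to0$ the axis and the pitch of such a helicoid tend to those of $\cH$.

Let $\Si$ be properly embedded in a ball $B$. A triple $(q,a,\nu)$ is a {\it core} of $\Si$ if $B_{2a/\delta}(q)\subset B$ and $a^{-1}(\Si-q)$ is $\delta$-close to $O\cH$, for an orthogonal map $O$ with $Oe_3=\nu$. Its {\it reach}, possibly infinite, is
\[\sigma=\inf\{|x-q|:\ x\in\Si\cap W(q,a,\nu),\ T_x\Si\text{ has slope greater than $\eta$ over }\nu^\perp\}.\]
By (a) and the definition of $W$,
\begin{equation}\label{scales}
\rho_\Si(q)\le2a\le\eta\sigma/2.
\end{equation}
A helicoidal blow-up gives cores $(q_j,a_j,\nu)$ for large $j$.

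\begin{theorem}\label{extend}
Given $p>2$ and $\eta\in(0,\eta_0]$, there exists $\e=\e(p,\eta)\in(0,\eta_0]$ such that the following holds. If $\Si$ is $\e$-minimal and has no necks in $B_s$, then every core of $\Si$ centered in $B_{s/2}$ has reach at least $\e s$.
\end{theorem}

We call an admissible sequence {\it tame} if for every $R$, and all large $j$, every core of $\Si_j$ centered in $B_R$ has reach at least $1$. Tameness is preserved by bounded translations and by dilations with factors at least $1$. In order to prove Theorem~\ref{extend}, we first prove Theorem~\ref{structure} for tame sequences.

\begin{lemma}\label{planes}
Let $\Si_j\to(\cL,S)$ be tame. Then the hypothesis of Lemma~\ref{leaves} holds. If $S\ne\emptyset$, the direction of every helicoidal blow-up is orthogonal to the leaves.
\end{lemma}

\begin{proof}
{\it Step 1: a minimal disk through each singular point.} Let $q\in S$. By Lemma~\ref{blowup} there is a helicoidal blow-up at $q$; choose one, with direction $\nu_q$. Its cores have reach at least $1$, so by the definition of $\rho_j$
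\begin{equation}\label{cone}
S\cap B_1(q)\subset\{x:\ \dist(x,q+\R\nu_q)\le\eta\,|(x-q)\cdot\nu_q|\}.
\end{equation}
Apply Lemma~\ref{sheets} to $O^{-1}(\Si_j-q_j)$. The limit $u=u^0$ solves the minimal surface equation, since $\e_j\to0$. Therefore $w=u(r,\theta+2\pi)-u(r,\theta)\ge0$ solves an equation $\dvg(M\nabla w)=0$. By Lemma~\ref{sheets}(iii), $M\to I$ as $r\to0$ and $w\le2r$. Lemma~\ref{separation} gives $w\equiv0$. Thus $u$ is a minimal graph over a punctured disk, and it extends smoothly with $u(0)=0$ and $\nabla u(0)=0$.

We have found a minimal graph $G_q$ over the disk of radius $\frac12$ centered at $q$ in $q+\nu_q^\perp$, with gradient at most $\eta$ and
\begin{equation}\label{tangent}
q\in G_q,\qquad T_qG_q=\nu_q^\perp.
\end{equation}
By \eqref{cone}, $G_q\setminus\{q\}$ misses $S$, and so it is an open subset of a leaf. This is a limit leaf. Otherwise Lemma~\ref{lift}, applied to an annulus in $G_q$ around $q$, would show that the graph of $u_j^0$ closes up after one turn, contrary to Lemma~\ref{sheets}(i).

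Since $G_q\cap B_{1/4}(q)$ is closed in $B_{1/4}(q)$, we also have:
\begin{equation}\label{trap}
\text{a path in a leaf that stays in $B_{1/4}(q)$ and meets $G_q$ lies in $G_q$.}
\end{equation}

{\it Step 2: limit leaves have smooth completions.} Let $L$ be a limit leaf. Add to it the points $q\in S$ with $G_q\setminus\{q\}\subset L$, using the $G_q$ as charts. We obtain a smooth minimal surface $\hat L$ in which the added points form a closed discrete set. We claim that $\hat L$ is complete.

If not, it contains a divergent path $\gamma$ of finite length, which we may take to lie in $L$. This path converges in $\R^3$ to a point $q$. We have $q\in S$, since otherwise the end of $\gamma$ would lie in one local graph of $\cL$ and converge in $L$. Discarding an initial segment, assume that $\gamma\subset B_{1/8}(q)$. The path does not lie in $G_q$, for then it would converge in $\hat L$. By \eqref{trap} it lies strictly on one side of $G_q$, say above.

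Suppose first that there are points $q_i\in S$ above $G_q$ with $q_i\to q$. By \eqref{trap}, for large $i$ the part of $G_{q_i}$ over the disk of radius $\frac18$ lies strictly above $G_q$. These graphs subconverge smoothly to a minimal disk through $q$, which agrees with $G_q$ near $q$ by the maximum principle. Hence, in a fixed neighborhood of $q$ and for large $i$, the graph $G_{q_i}$ separates $q$ from a given point of the end of $\gamma$. So $\gamma$ meets $G_{q_i}$, and lies in it by \eqref{trap}. This gives $q\in G_{q_i}\setminus\{q_i\}$, which is impossible as $q\in S$.

Otherwise there is a small ball $B_t(q)$ that contains no point of $S$ above $G_q$. The parts of the limit leaves that lie in this ball, on or above $G_q$, form a minimal lamination of $B_t(q)\setminus\{q\}$. Let $x\in B_{t/2}(q)$ be a point of this lamination. By \eqref{trap}, paths of length at most $|x-q|/2$ from $x$ in its leaf stay in a compact set disjoint from $S$. So (A) gives $|A|(x)\le c/|x-q|$. By (B) the lamination extends across $q$. The end of $\gamma$ then lies in the local graph of the extended lamination through $q$. This graph is contained in $G_q$, a contradiction. The claim follows.

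{\it Step 3: conclusion.} Points have zero capacity, so by (A) the two-sided cover of $\hat L$ is stable. Hence $\hat L$ is a plane, and it meets $S$ in a discrete set. Two such planes cannot meet along a line, since distinct leaves are disjoint. By Step 1 they cover $S$. This is the hypothesis of Lemma~\ref{leaves}. Finally, a helicoidal blow-up can only occur at a point of $S$, by \eqref{scales}, and the blow-up chosen in Step 1 was arbitrary. So the last statement follows from \eqref{tangent}.
\end{proof}

We record a consequence. Let $(y_j,b_j,\nu_j)$ be cores of a tame sequence, with $y_j$ bounded and $b_j\le1$. The sequence $b_j^{-1}(\Si_j-y_j)$ is tame, and by (a) none of its limits consists of parallel planes. By Lemmas~\ref{planes} and~\ref{leaves},
\begin{equation}\label{exact}
b_j^{-1}(\Si_j-y_j)\ \text{ subconverges in $\R^3$ to a helicoid.}
\end{equation}

In the next lemma, the idea of reading the direction of $S$ from nearby helicoids is due to Meeks~\cite{me}. Lifts of commutators were used in a related setting by Bernstein and Tinaglia~\cite{bet}.

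\begin{lemma}\label{line}
Let $\Si_j\to(\cL,S)$ be tame and $S\neq\emptyset$. Then $S$ is one straight line and $\cL$ is the foliation of its complement by the planes orthogonal to it.
\end{lemma}

\begin{proof}
By Lemmas~\ref{planes} and~\ref{leaves} we may assume that all leaves are horizontal. The horizontal plane through each point of $S$ gives a leaf, so it suffices to show that $S$ is one vertical line. Let $\Pi$ denote the projection to $\{x_3=0\}$.

{\it Step 1: $S$ is a union of vertical lines.} Let $q\in S$ and let $(q_j,a_j)$ be a helicoidal blow-up at $q$. Fix $T>0$ and $0<\tau<1/(2T)$, and write $z(y)=(y-q_j)\cdot e_3$. Consider the cores $(y,b,\nu)$ of $\Si_j$ such that
\begin{equation}\label{chain}
0\le z(y)\le T,\qquad|\Pi(y-q_j)|+b\le a_j+\tau z(y).
\end{equation}
The core at $q_j$ is one of them. For fixed $j$ their scales have a positive lower bound, by \eqref{scales}. So we can choose one, $(y_j,b_j,\nu_j)$, such that $z(y_j)+b_j$ exceeds the supremum of $z$ over all of them.

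By \eqref{exact}, along a subsequence $b_j^{-1}(\Si_j-y_j)$ converges to a helicoid $x_0+\mu O\cH$. Since $\cL$ is flat, $b_j\to0$. By \eqref{scales} the limit points of $y_j$ lie in $S$, and by Lemma~\ref{planes} the axis of this helicoid is vertical. A translation of a helicoid along its axis is also a rotation of it, so we may take for $x_0$ any point of the axis. Choose it so high that
\[x_0\cdot e_3\ge1,\qquad\tau\,x_0\cdot e_3\ge|\Pi x_0|+\mu.\]
For large $j$, $(y_j+b_jx_0,\mu b_j,Oe_3)$ is a core. It satisfies the second condition in \eqref{chain}, and its height is at least $z(y_j)+b_j$. By the choice of $y_j$ its height must exceed $T$. Thus $z(y_j)\to T$, and $S$ contains a point within distance $\tau T$ of $q+Te_3$. Letting $\tau\to0$ gives $q+Te_3\in S$. In the same way $q-Te_3\in S$.

{\it Step 2: there is only one line.} By \eqref{cone}, distinct points of $\Pi(S)$ are at distance at least $1$. Suppose that $z_1,z_2$ are two of them. Choose a line $\Gamma$ in $\{x_3=0\}$ that separates them and misses $\Pi(S)$, and a point $o\in\Gamma$. For $i=1,2$ let $\alpha_i$ be a loop that goes from $o$ to a small circle around $z_i$, turns once around it, and comes back the same way. We take $\alpha_i$ disjoint from $\Pi(S)$ and meeting $\Gamma$ only at its endpoints.

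On compact sets disjoint from $S$ the slope of $\Si_j$ tends to zero uniformly. So a fixed compact path in the complement of $\Pi(S)$ lifts to $\Si_j$, for large $j$, from any starting point of height in $[-3,3]$. The height changes by $o(1)$ along the lift, and lifting preserves the vertical order.

Number the finitely many points of $\Si_j$ over $o$ with height in $[-3,3]$ consecutively, from bottom to top. Lifting $\alpha_i$ sends consecutive points with height in $[-2,2]$ to consecutive points, as one sees by lifting $\alpha_i^{-1}$. Hence it acts on them as a shift $k\mapsto k+d_i$. Lemma~\ref{sheets}(i), applied to a helicoidal blow-up at $z_i$, provides a lift of the circle that does not close up. So $d_1,d_2\ne0$ along a subsequence.

Let $k$ be the number of a point $x$ over $o$ with height in $[-1,1]$. The lift $\gamma$ of $\alpha_1\alpha_2\alpha_1^{-1}\alpha_2^{-1}$ from $x$ is closed, and its length is at most some $\ell$ independent of $j$. It passes over $\Gamma$ exactly at the points
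\[k+d_1,\qquad k+d_1+d_2,\qquad k+d_2,\qquad k.\]
At the second and the fourth it passes from the side of $z_2$ to the side of $z_1$. Now lift through $x$ the segment of $\Gamma$ of length $40\ell$ centered at $o$. We get an arc in $\Si_j$ with endpoints outside $B_{10\ell}(x)$, whose only point over $o$ is $x$. Since $d_1,d_2\ne0$, the curve $\gamma$ crosses this arc once or twice, always in the same direction. So $\gamma$ is not null-homotopic in $\Si_j\cap B_{10\ell}(x)$, contrary to the absence of necks.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{extend}.}
Suppose the theorem fails. Then there are $\e_j$-minimal surfaces with no necks in $B_1$, with $\e_j\to0$, each having a core centered in $B_{1/2}$ with reach less than $\e_j$. Let $K_j=\e_j^{-1/2}$. Given a core of reach $\sigma$, replace it, if possible, by a core of reach less than $\sigma/2$ whose center is within distance $K_j\sigma$, and repeat. The centers move by at most $2K_j\e_j\to0$ in total. The process stops, by \eqref{scales}, since $\rho_j$ has a positive minimum on $\overline B_{3/4}$.

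Apply a similarity so that the last core is $(0,a_j,e_3)$, with $O=I$ and reach $2$. The resulting sequence $\Si_j$ is admissible, and all its cores centered in $B_{2K_j}$ have reach at least $1$. Thus it is tame. By \eqref{scales}, $a_j\le1$. There are points $x_j\in\Si_j\cap W(0,a_j,e_3)$, with $|x_j|\to2$, at which the slope over $\{x_3=0\}$ exceeds $\eta$.

Pass to a subsequence such that $x_j\to x$, $a_j\to a$ and $\Si_j\to(\cL,S)$. By \eqref{exact} we may also assume that $a_j^{-1}\Si_j$ converges to a helicoid $\cH'$, which is $2\delta$-close to $\cH$.

If $a>0$, then $x/a$ is a point of $\cH'\cap W(0,1,e_3)$ with slope at least $\eta$. This contradicts (b).

If $a=0$, then $0\in S$. By Lemmas~\ref{planes} and~\ref{line}, $S$ is the line through the origin parallel to the axis of $\cH'$, and the leaves are orthogonal to it. By (b), $S$ makes an angle at most $\eta/4$ with the vertical, while $x$ makes an angle at least $\arctan\eta$ with the vertical. So $x\notin S$, and the slope of $\Si_j$ at $x_j$ has limit at most $\tan(\eta/4)<\eta$. This contradiction finishes the proof.
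\qed

\noindent\textit{Proof of Theorem~\ref{structure}.}
By Lemma~\ref{neck} the sequence is admissible, and by Theorem~\ref{extend} every admissible sequence is tame. Pass to a subsequence with $\Si_j\to(\cL,S)$. If $S=\emptyset$, Lemma~\ref{leaves} gives (i) or (ii). Otherwise Lemmas~\ref{line}, \ref{blowup} and~\ref{planes} give (iii).
\qed

\noindent\textit{Proof of Theorem~\ref{onesided}.}
Let $\Si_j\subset\{x_3>0\}$ be $\e_j$-minimal and have no necks in $B_1$, with $\e_j\to0$, and let $x_j\in\Si_j$ tend to the origin. It suffices to prove the conclusions, along a subsequence, for the component $\Si_j'$ of $\Si_j\cap B_{1/2}$ containing $x_j$. Assume that $\Si_j\to(\cL,S)$ in $B_1$.

If $q\in S\cap D_1$, then $\rho_j(q)^{-1/2}(\Si_j-q)$ is admissible and has a singular point at the origin. By Theorem~\ref{extend} and Lemma~\ref{line} it subconverges, as a set, to all of $\R^3$. This is impossible, since it lies in a half-space. Thus $S\cap D_1=\emptyset$.

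The set $\cL\cap D_1$ contains the origin and is closed in $D_1$. It is open by the maximum principle. So $D_1$ is a leaf. Near $\overline D_{3/4}$ the local graphs of $\Si_j$ have a uniform size, and those through points tending to $D_1$ converge in $C^1$ to pieces of $D_1$. Continuing the one through $x_j$ along rays, we find in $\Si_j$ the graph of a function $u_j$ with $u_j\to0$ in $C^1(D_{3/4})$. This graph contains $\Si_j'$. By \eqref{grapheq} and Lemma~\ref{elliptic}, $u_j\to0$ in $W^{2,p}(D_{2/3})$, which proves the first statement.

Under the additional hypothesis, the mean curvature of the graph tends to zero in $W^{1,p}(D_{2/3})$, hence in $C^{1-2/p}$. The Schauder estimates then give $u_j\to0$ in $C^2(D_{1/2})$.
\qed

Since $\eta$ is arbitrary in Theorem~\ref{extend}, we also obtain a generalization of a theorem of White~\cite{wh} on minimal disks.

\begin{corollary}\label{curve}
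Let $\Si_j$ be properly embedded surfaces with no necks in $B_1$, with $\sup|H|$ or $\int|H|^p$ uniformly bounded. Then the set $S=\{x\in B_1:\rho_j(x)\to0\}$ is locally contained in a $C^1$ curve.
\end{corollary}

\begin{proof}
In a ball of radius $t$ the surfaces are $Ct^{1-2/p}$-minimal, with $C$ independent of $j$. By Lemma~\ref{blowup}, with $s_j=\rho_j(q)^{1/2}$, each $q\in S$ has a helicoidal blow-up, with some direction $\nu_q$. Given $\eta$ and a compact set $K\subset B_1$, Theorem~\ref{extend} provides $t>0$ such that \eqref{cone} holds, with $B_t(q)$ in place of $B_1(q)$, for all $q\in S\cap K$. So the line through two points $q,q'\in S\cap K$ makes angles with $\R\nu_q$ and $\R\nu_{q'}$ that tend to zero uniformly as $|q-q'|\to0$. Hence $S$ is locally a graph over a closed subset of a line, and Whitney's $C^1$ extension theorem applies to this graph.
\end{proof}

\begin{remark}\label{sharp}
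\rm The following examples concern the hypotheses of Theorem~\ref{onesided}.

{\it The exponent cannot be $2$.} On $D_1$ let $u=tx_1\log\log\big(100/(x_1^2+x_2^2+\tau)\big)$, with $t,\tau\in(0,1)$. The supremum of $|u|$ and the $L^2$ norm of $A$ on its graph are $O(t)$, uniformly in $\tau$, while $|\nabla u(0)|\to\infty$ as $\tau\to0$.

{\it The constant $\e$ must be small.} Take a horizontal disk and, just above it, the boundary of a fixed smooth convex body with a flat lower face. Join them by a catenoid of waist radius $a$, cut off at a fixed distance from its axis. As $a\to0$ we get disks in a half-space with uniformly bounded $H$ that are not graphs near the origin.

{\it Properness cannot be replaced by an intrinsic condition.} Let $F$ be the universal covering map of a vertical catenoid of waist radius $a$, with unit normal $n$ and angle function $\theta$. Restrict it to a closed geodesic disk of radius $2$ centered on the waist. For small $t>0$ the map $F+t\theta n$ is an embedding, because $\theta$ separates the points of each fiber of $F$. As $t\to0$ its mean curvature tends to zero in every $C^k$ and $W^{k,p}$ norm. At the center its injectivity radius exceeds $1$ and $|A|\to\sqrt2/a$. Yet it lies in a slab of width $O(a\log(1/a))$. Thus the intrinsic one-sided estimates of~\cite{cmcy,mt2} do not extend to variable mean curvature, and one-sidedness cannot replace the bound on the total curvature in the intrinsic estimate of~\cite{bt1}.
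\end{remark}

\section{Positive mean curvature and area}\label{pos}

In this section we prove Theorem~\ref{positive}. Neighboring sheets of a helicoid have opposite orientations. So if $H$ does not vanish, the separation of one such pair is a strict supersolution, and we will see that this contradicts Lemma~\ref{separation}.

Let $g$ be a smooth metric on a closed ball in $\R^3$ and let $\int F(x,u,\nabla u)\,dx$ be the $g$-area of the graph of $u$, where $F=F(x,z,\xi)$. The first variation formula reads
\begin{equation}\label{EL}
\dvg F_\xi(x,u,\nabla u)-F_z(x,u,\nabla u)=\pm|H|\sqrt{\det g},
\end{equation}
with the positive sign when the mean curvature vector points to the upper side of the graph. Subtracting the equations of two functions with bounded gradient gives an equation \eqref{linear} for their difference, in which $M$ is the average of $F_{\xi\xi}$ along the segment joining them.

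\medskip
\noindent\textit{Proof of Theorem~\ref{positive}.}
In this proof constants may depend on $N$, $H_0$ and $H_1$, and we take $p=4$. In normal coordinates $y$ centered at $x$, the metric differs from the Euclidean one by $O(|y|^2)$ and has bounded Christoffel symbols. So the Euclidean mean curvature and second fundamental form of $\Si$ satisfy
\[|H_{euc}|\le c+c|y|^2|A_{euc}|.\]
Thus $\Si\cap B_t$ is $ct$-minimal for all $t\le s$. Let $\e$ be given by Theorem~\ref{extend} with $\eta=\eta_0$. Choose $s_0$ below the injectivity radius of $N$, with $cs_0\le\e$, and so that lengths in the two metrics differ by a factor at most $2$. By Lemma~\ref{neck}, $\Si$ has no necks.

It suffices to bound $\rho_\Si(0)$ from below. Indeed, this gives the bound on the slope, and Lemma~\ref{elliptic} then bounds the local graph through the origin in $C^{1,1/2}$. The estimate for $|A|(x)$ follows from the Schauder estimates for \eqref{EL}.

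Suppose then that $s$ is fixed and $\rho_j(0)\to0$ for a sequence $\Si_j$ as in the statement. By Lemma~\ref{blowup}, with $s_j=\rho_j(0)^{1/2}$, there is a helicoidal blow-up $(q_j,a_j)$ at the origin. By Theorem~\ref{extend} its cores have reach at least $t=\e s$. Change coordinates by $y\mapsto O^{-1}(y-q_j)/t$ and multiply the metric by $t^{-2}$. The hypotheses of Lemma~\ref{sheets} now hold in $B_1$. Along a subsequence the metrics converge smoothly to a metric $g$ that is Euclidean at the origin. The mean curvatures satisfy $tH_0\le|H|\le tH_1$.

The mean curvature vector is continuous and does not vanish. By Lemma~\ref{sheets}(ii) there is $k\in\{0,1\}$ such that, along a subsequence, it points to the upper side on the graph of $u_j^k$ and to the lower side on the graph of $u_j^{k+1}$. Pass to the limit in \eqref{EL}, taking weak-$*$ limits of the right-hand sides, and subtract. We find that $w=u^{k+1}-u^k\ge0$ solves \eqref{linear} with $\lambda\le f\le C\lambda$ for some $\lambda>0$. By Lemma~\ref{sheets}(iii), $w\le2r$ and $M\to F_{\xi\xi}(0,0,0)=I$ as $r\to0$. This contradicts Lemma~\ref{separation}.
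\qed

For boundaries, bounds on the area and on the total curvature now follow.

\begin{corollary}\label{area}
Given a closed Riemannian three-manifold $N$, $0<H_0\le H_1$ and $i_0>0$, there exists $C$ such that the following holds. Let $\Si$ be the boundary of a smooth domain $\Omega\subset N$, with mean curvature vector pointing into $\Omega$. If $H_0\le|H|\le H_1$ and the injectivity radius of $\Si$ is at least $i_0$, then
\[\area\Si+\int_\Si|A|^2\le C.\]
In particular the genus of $\Si$ is bounded.
\end{corollary}

\begin{proof}
By the proof of Theorem~\ref{positive} there is a uniform $r>0$ such that $\rho_\Si(0)>4r$ in normal coordinates at any point of $\Si$. After a rotation, $\Si\cap B_r$ is covered by the local graphs over $D_{2r}$ that meet the segment $\{te_3:|t|\le3r/2\}$. These graphs satisfy uniform interior $W^{2,p}$ estimates. Since $\Si$ is covered by a bounded number of such balls, it suffices to bound the number of graphs.

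If this number were unbounded along a sequence, there would be three consecutive graphs whose distances along the segment tend to zero. The mean curvature vector points to alternating sides on them, because $\Si=\partial\Omega$. So there are two of them on which it points toward the other one. As in the previous proof, the limit $w\ge0$ of their difference solves \eqref{linear} on $D_r$ with $f\ge\lambda>0$. Since $w(0)=0$, the weak Harnack inequality~\cite[Theorem 8.18]{gt} gives $w\equiv0$, which is absurd. The bound on the genus follows from the Gauss equation and the Gauss-Bonnet theorem.
\end{proof}

The assumption $H_0>0$ is needed in both results, as is shown by rescaled helicoids and by totally geodesic tori in a flat three-torus.

\section{Appendix}

In this Appendix we collect the elliptic estimates and the elementary topological facts used above.

\begin{lemma}\label{elliptic}
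There exists $\kappa_0=\kappa_0(p)\in(0,\frac12]$ such that the following holds. If $u\in C^2(D_2)$ satisfies \eqref{ineq} with $\kappa\le\kappa_0$, then
\[\|u\|_{C^{1,1-2/p}(D_1)}+\|u\|_{W^{2,p}(D_1)}\le c\Big(\sup_{D_2}|u|+\|f\|_{L^p(D_2)}\Big).\]
If moreover $u\ge0$, then $\sup_{D_1}u\le c\big(\inf_{D_1}u+\|f\|_{L^p(D_2)}\big)$.
\end{lemma}

\begin{proof}
Write $\Delta u=\chi\,(\kappa|D^2u|+f)$, with $\chi$ measurable and $|\chi|\le1$. Let $M=I-\kappa\chi D^2u/|D^2u|$, with $M=I$ where $D^2u=0$. Then $M_{ij}D_{ij}u=\chi f$ and $|M-I|\le\kappa$. The $W^{2,p}$ estimate follows from the Calder\'on-Zygmund inequality by absorbing the term with $M-I$, as in the proof of~\cite[Theorem 9.11]{gt}. The H\"older estimate follows from the Sobolev embedding. The Harnack inequality follows from~\cite[Theorems 9.20 and 9.22]{gt}.
\end{proof}

\begin{lemma}\label{neck}
A surface $\Si$ properly embedded in $B_s$ has no necks if either
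\begin{itemize}
\item[i.] it is $\e$-minimal with $\e<1/4$ and its components are disks, or
\item[ii.] $\Si=M\cap B_s$, where $M$ has injectivity radius at least $s$ at the points of $\Si$, for an ambient metric whose lengths in $B_s$ differ from Euclidean lengths by a factor at most $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ be a closed curve in $\Si$ through $x$ of length at most $\ell$, where $B_{10\ell}(x)\subset B_s$. In case (ii), $\gamma$ lies in the closed geodesic ball of $M$ of radius $\ell$ centered at $x$, which is a disk contained in $B_{10\ell}(x)$.

In case (i) assume that $s=1$, and choose $r\in(\ell/2,\ell)$ such that $\partial B_r(x)$ is transverse to $\Si$. The component of $\Si\cap\overline B_r(x)$ that contains $\gamma$ is a compact domain in an open disk. So it lies in a closed disk $\Delta\subset\Si$ with $\partial\Delta\subset\partial B_r(x)$. It suffices to show that $\Delta\subset B_{2\ell}(x)$.

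Suppose that $y\in\Delta$ and $|y-x|\ge2\ell$. The unit vectors $e$ with $e\cdot(y-x)\ge|y-x|/2$ form a spherical cap of area $\pi$. For each of them, the maximum of $z\mapsto e\cdot z$ on $\Delta$ is attained only at interior points. Let $E$ be the compact set of all these maximum points. It lies on the boundary of the convex hull of $\Delta\subset B_1$, so $\area E\le4\pi$. On $E$ the second fundamental form is semidefinite, so $|A|\le|H|$ and $0\le K_\Si\le H^2/4$. Then \eqref{emin} gives $|H|/2\le\e+h$ on $E$. The Gauss image of $E$ contains $e$ or $-e$ for every $e$ in the cap. Hence, by H\"older's inequality,
\[\sqrt\pi\le\Big(\int_EK_\Si\Big)^{1/2}\le\|\e+h\|_{L^2(E)}\le4\e\sqrt\pi,\]
which contradicts $\e<1/4$.
\end{proof}

\end{document}
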